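# Matroid Intersection with $n^{3/2+o(1)}$ Independence Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that finds a maximum-weight common independent set of two matroids on $n$ elements, with integer weights bounded by $W$, using $n^{3/2+o(1)}\log(2W)$ independence queries. In terms of $n$, the best previous bounds were $\tilde O(n^{7/4})$ without weights and $\tilde O(n^2\log W)$ with weights. Apart from the factor $n^{o(1)}\log(2W)$, our bound matches the best one known for the unweighted problem under the stronger rank oracle. We also show that one augmenting path can be found with $n^{1+o(1)}$ independence queries.

## 1. Introduction

Let $M_1,M_2$ be matroids on an $n$-element set $V$, and let $r$ be the maximum size of a common independent set. An *independence query* asks whether a set is independent in $M_i$. A *rank query* returns its rank.

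Cunningham [Cun86] solved matroid intersection with $O(nr^{3/2})$ independence queries. Binary search reduced this to $\tilde O(nr)$ [Ngu19, CLSSW19], and [BBMN21] gave the first subquadratic bound. The best previous bounds for exact solutions are as follows.

| Problem | Oracle | Previous bound | This paper |
|---|---|---|---|
| Unweighted | independence | $\tilde O(nr^{3/4})$ [Bli21] | $n^{1+o(1)}\min(n^{1/2},r^{2/3})$ |
| Weighted | independence | $\tilde O(nr\log W)$ [EN26] | $n^{3/2+o(1)}\log(2W)$ |
| Weighted | rank | $\tilde O(nr^{3/4}\log W)$ [Tu22] | $n^{3/2+o(1)}\log(2W)$ |
| Unweighted | rank | $\tilde O(n\sqrt r)$ [CLSSW19] | not improved |
| One augmenting path | independence | $\tilde O(n\sqrt r)$ [BBMN21] | $n^{1+o(1)}$ |

Whether the two oracles are equally efficient for matroid intersection was asked in [BBMN21], and Terao returns to the question in his work on matroid partition [Ter23]. As a function of $n$, we close the polynomial gap between the known bounds.

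**Theorem 1.** Given integer weights $w$ with $|w_e|\le W$, where $W\ge1$, a randomized algorithm finds a maximum-weight common independent set using $n^{3/2+o(1)}\log(2W)$ independence queries in expectation. Its output is always correct.

**Theorem 2.** Given a common independent set, $n^{1+o(1)}$ independence queries suffice, with high probability, to find a shortest augmenting path or determine that none exists.

Huang and Kobayashi [HK26] find a common independent set of size at least $(1-\varepsilon)r$ with $O(n\log r/\varepsilon^2)$ independence queries. Taking $\varepsilon=\Theta(r^{-1/3})$ and finishing with Theorem 2 gives the bound $n^{1+o(1)}r^{2/3}$ in the table.

Throughout, $n^{o(1)}$ can be taken to be $2^{O(\sqrt{\log n\log\log n})}$. The results concern query complexity. The remaining work is a polynomial number of arithmetic operations and uniform random draws.

### Method and credits

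The proof has three parts.

1. **Accelerating the dual (Section 3).** We average the weight-splitting dual [Fra81] over a tree of random perturbations. At every point and every depth, only $n^{1+o(1)}$ element copies are close to entering or leaving their greedy base. This makes an accurate proximal step cost $n^{1+o(1)}$ queries, and acceleration needs $\tilde O(\sqrt n)$ such steps. We draw on randomized smoothing [DBW12], multilevel sampling [Gil08], anchored variance reduction [JZ13], sparse subgradient changes [CLSW17], and accelerated proximal iteration [Gül92].

2. **Rounding (Section 4).** We adapt the girth-doubling argument of [FGT16, GT17] to turn dual solutions into two optimal bases that differ in $\tilde O(\sqrt n)$ elements.

3. **Shortest paths (Section 5).** We remove each remaining difference with $n^{1+o(1)}$ queries. The tool is a short vertex sequence along which distances can be propagated in one sweep. Its construction is inspired by DAG projections [HJS26] and uses ideas from directed low-diameter and padded decompositions [BNW22, Li25].

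## 2. Preliminaries

We assume $n$ is sufficiently large. Logarithms are binary, $\|\cdot\|$ is the Euclidean norm, and $y(B)=\sum_{e\in B}y_e$.

For a matroid with weights $y$, let $B(y)$ be the greedy maximum-weight base, with ties broken by a fixed order. Put $h(y)=y(B(y))$. An *exchange pair* of an independent set $I$ is a pair $(u,v)$ with $u\in I$, $v\notin I$, and $I-u+v$ independent.

We use the following standard facts; see [Sch03, Chapters 39–41].

- **(F1)** A base is $y$-maximum if and only if $y_u\ge y_v$ for all its exchange pairs. Consequently, if $y'_e>y'_f$ always implies $y_e>y_f$, every $y$-maximum base is $y'$-maximum.
- **(F2)** For bases $B,B'$, the exchange pairs of $B$ contain a perfect matching between $B\setminus B'$ and $B'\setminus B$. Conversely, if $B$ is a base and a set $B'$ admits exactly one such matching, then $B'$ is a base.
- **(F3)** The $y$-maximum bases form a matroid $M^y$. It is a direct sum with one summand for each value of $y$. A set $I$ of elements of value $z$ is independent in its summand if and only if $I\cup\{e\in B(y):y_e>z\}$ is independent in $M$.
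- **(F4)** Suppose some elements are prescribed to be in or out of the base, consistently with at least one base. The greedy base under these prescriptions costs one query per free element. One further consistent prescription changes it by at most one exchange, and does not change it if it already complies.

**Lemma 3 (batched search).** Let $I$ be independent, $X\subseteq I$, and $Y\cap I=\emptyset$. Give the elements real keys, and consider the graph of exchange pairs between $X$ and $Y$. With $O((|X|+|Y|)\log n)$ queries, we can find a least-key neighbor of every element that has a neighbor.

*Proof.* For nonempty $X'\subseteq X$, an element $v\in Y$ has a neighbor in $X'$ exactly when $(I\setminus X')+v$ is independent. Binary search therefore finds its least-key neighbor [Ngu19, CLSSW19].

For the other direction, process $Y$ in increasing key order. For each $v$, repeatedly find a still unassigned neighbor in $X$ and assign it to $v$. There are at most $|X|$ successful searches and $|Y|$ unsuccessful ones. ∎

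### The dual

Add $n$ free elements of weight zero to both matroids, and truncate both to rank $n$. The new elements form a common base, and a maximum-weight common base solves the original problem. From now on, $V$ and $n$ refer to the enlarged ground set, and $r_0$ is the common rank.

Let $M=M_1\oplus M_2$, on a set $E$ consisting of two copies of $V$. Define $T\theta=(\theta,-\theta)\in\mathbb R^E$ for $\theta\in\mathbb R^V$. For $p=(p_1,p_2)\in\mathbb R^E$, put
$$H_p(\theta)=h(p+T\theta),$$
where $h$ refers to $M$. This function is convex and $\sqrt n$-Lipschitz. Every common base $B$ satisfies
$$H_p(\theta)\ge(p_1+p_2)(B)\qquad\text{for all }\theta. \tag{1}$$

Call $p$ **$(s,Z)$-good** if
$$H_p(\theta)\ge H_p(0)-s-Z\|\theta\|\qquad\text{for all }\theta.$$

## 3. Accelerating the dual

**Proposition 4.** Suppose $p$ is $(s,Z)$-good, with $s>0$ and $0\le Z\le n$. Using $n^{3/2+o(1)}$ expected queries, we can find, with probability $1-O(n^{-3})$, a vector $x$ such that $\|x\|\le s/2$ and $p+Tx$ is $(s/2,Z+7)$-good.

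Rescaling $p$ and $s$ together preserves $Z$, so assume $s=16n$. Write $H=H_p$.

### 3.1 Margins

For $y\in\mathbb R^E$, define the *threshold* and *margin* of $e$ by
$$\tau_e(y)=\sup\{t:e\in\operatorname{span}\{f\ne e:y_f\ge t\}\},\qquad m_e(y)=|y_e-\tau_e(y)|.$$
Infinite values are allowed. Greedy takes $e$ if $y_e>\tau_e(y)$ and rejects it if $y_e<\tau_e(y)$.

If $e\notin B(y)$, its threshold is the least weight of its exchange partners, which form its fundamental circuit. If $e\in B(y)$, its threshold is the greatest weight of its exchange partners, which form its fundamental cocircuit. In both cases, $m_e(y)$ is the least gap $y_u-y_v$ over exchange pairs of $B(y)$ containing $e$.

We need three consequences.

**(M1)** If all coordinates of $y'-y$ lie in an interval of length $\delta$, then $y_e-\tau_e(y)$ changes by at most $\delta$. This holds because $\tau_e$ is monotone and commutes with adding a constant to all weights.

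**(M2)** Every base $B'$ satisfies
$$\sum_{e\in B'\triangle B(y)}m_e(y)\le2\bigl(h(y)-y(B')\bigr).$$
To see this, sum the gaps in the matching given by (F2).

**(M3)** Let $B_0$ be a base and $A\subseteq E$. Let $B_A$ be the greedy base for $y$ among bases that agree with $B_0$ outside $A$. Then
$$|B_A\triangle B(y)|\le2\,|(B(y)\triangle B_0)\setminus A|.$$
Indeed, first impose the prescriptions that $B(y)$ already satisfies. Then impose the others one at a time and apply (F4).

### 3.2 A tree of perturbations

Put $b=2^{\lceil\sqrt{\log n}\rceil}$ and $\kappa_i=b^{-i}$. Let $k$ be least such that $\kappa:=\kappa_k\le n^{-20}$. Thus $k=O(\sqrt{\log n})$.

Take a complete $b$-ary tree of depth $k$; it has polynomial size. Give each edge from depth $i$ to depth $i+1$ an independent uniform vector in $[0,\kappa_i]^E$. Let $\xi_u$ be the sum of these vectors on the path from the root to node $u$. The vectors are drawn once and stay fixed throughout this section.

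Averaging over a uniform leaf $\omega$, define
$$F(\theta)=\mathbb E_\omega\,h(p+T\theta+\xi_\omega).$$
The function $F$ is convex. Since $\xi_\omega\in[0,2]^E$,
$$H\le F\le H+4n. \tag{2}$$

Let $\mathcal K=\{\theta:\|\theta\|\le n^2\}$. For an *anchor* $a\in\mathcal K$, write $y_u=p+Ta+\xi_u$. The *active set* of the root is $E$. For a node $u$ at depth $i\ge1$, it is
$$A_u=\{e:m_e(y_u)\le3\kappa_i\}.$$

By (M1), an element outside $A_u$ has margin greater than $2\kappa_i$ at each child, so active sets decrease down the tree. At every descendant of $u$, such an element keeps its status in the greedy base and has margin greater than $\kappa_i$.

**Lemma 5.** There is $N=2^{O(k)}n\log n$ such that, with probability at least $1-2^{-n}$,
$$\sum_{u\text{ at depth }i}|A_u|\le N$$
simultaneously for all depths $i$ and **all** anchors $a\in\mathcal K$.

*Proof.* A grid of spacing $\kappa$ covering $\mathcal K$ has $2^{O(n\log n)}$ points. Moving an anchor to its nearest grid point changes margins by at most $\kappa$. It therefore suffices to consider grid anchors and the sets $A'_u$ defined with $4\kappa_i$ in place of $3\kappa_i$. These sets also decrease down the tree. Let $N_i$ be their total size at depth $i$.

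Fix a grid anchor and condition on the vectors down to depth $i$. Let $c$ be a child of a depth-$i$ node $u$. We claim that, for every $Y\subseteq A'_u$,
$$\Pr[Y\subseteq A'_c\setminus B(y_c)]\le(4/b)^{|Y|}. \tag{3}$$

Condition further on the coordinates of $y_c$ outside $Y$. On the event in (3), $B(y_c)$ is the greedy base of $M\setminus Y$, which is now fixed. The thresholds of the elements of $Y$ are determined by this base and its weights, so they are fixed too. Each coordinate in $Y$ must therefore fall in a prescribed interval of length $4\kappa_{i+1}$. These coordinates are independent and uniform on intervals of length $\kappa_i$. This proves (3).

The same bound holds for $Y\subseteq A'_c\cap B(y_c)$. On that event the base is $Y$ together with the greedy base of $M/Y$, and the relevant thresholds depend only on weights outside the base.

Summing (3) over $Y$ gives
$$\mathbb E\,2^{|A'_c\setminus B(y_c)|}\le(1+4/b)^{|A'_u|}.$$
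The nodes at depth $i+1$ are conditionally independent. Hence $X=\sum_c|A'_c\setminus B(y_c)|$, summed over that depth, satisfies $\mathbb E\,2^X\le e^{4N_i}\le2^{6N_i}$. The same holds for elements inside the bases. By Markov's inequality,
$$\Pr[N_{i+1}>12N_i+2\lambda]\le2^{1-\lambda}.$$
Choose $\lambda=O(n\log n)$ large enough for a union bound over grid points and depths. Since $N_0=2n$, the lemma follows. ∎

Assume from now on that this event holds. Its failure contributes negligibly to the expected cost, because the procedures below always use polynomially many queries.

For any anchor, we can compute all bases $B(y_u)$ and active sets from the root down. At a child $c$ of $u$, the base is prescribed outside $A_u$, so greedy costs $|A_u|$ queries. Every exchange pair with gap small enough to witness membership in $A_c$ has both ends in $A_c\subseteq A_u$. Lemma 3 therefore finds $A_c$ with $O(|A_u|\log n)$ queries.

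Thus **preparing an anchor** costs $O(kbN\log n)=n^{1+o(1)}$ queries.

### 3.3 A multilevel subgradient estimator

Define
$$g(\theta)=T^\top\mathbb E_\omega\mathbf 1_{B(p+T\theta+\xi_\omega)}\in\partial F(\theta),$$
and, for an anchor $a$,
$$D(\theta)=F(a)-F(\theta)-\langle g(\theta),a-\theta\rangle\ge0.$$

**Lemma 6.** After preparing $a$, we can sample, for any $\theta$, a vector $\hat g$ with
$$\mathbb E\hat g=g(\theta),\qquad \mathbb E\|\hat g\|^2\le8kn+\frac{32k^2}{\kappa}D(\theta),$$
using $O(kbN\kappa)$ expected queries.

*Proof.* Choose a uniform leaf $\omega$, with root-to-leaf path $u_0,\dots,u_k$. Let $B^i$ be the greedy base for $p+T\theta+\xi_\omega$ among bases that agree with $B(y_\omega)$ outside $A_{u_i}$. In particular, $B^0$ is unconstrained.

Put $D_\omega=h(y_\omega)-y_\omega(B^0)$. By the definitions, $\mathbb E_\omega D_\omega=D(\theta)$. Elements outside $A_{u_i}$ have margin greater than $\kappa_i$ at $y_\omega$. Thus (M2) and (M3) give $|B^i\triangle B^0|\le4D_\omega/\kappa_i$, and hence
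$$|B^{i-1}\triangle B^i|\le8D_\omega/\kappa_i. \tag{4}$$

For $1\le i\le k$, let $\chi_i$ be an independent Bernoulli variable of mean $q_i=\kappa/\kappa_i$. Output
$$\hat g=T^\top\left(\mathbf 1_{B^k}+\sum_{i=1}^k\frac{\chi_i}{q_i}\bigl(\mathbf 1_{B^{i-1}}-\mathbf 1_{B^i}\bigr)\right),$$
computing only the bases that are needed. The expectation telescopes to $g(\theta)$.

By (4), each term of the sum has second moment at most $8D(\theta)/\kappa$. Using $\|T^\top z\|^2\le2\|z\|^2$ and Cauchy–Schwarz,
$$\mathbb E\|\hat g\|^2\le2(k+1)\bigl(2n+8kD(\theta)/\kappa\bigr).$$
This implies the stated bound.

Computing $B^i$ costs $|A_{u_i}|$ queries, which averages to at most $\kappa_iN$. The expected cost is therefore at most
$$\kappa N+\sum_{i=1}^k2q_i\kappa_{i-1}N=(1+2kb)\kappa N.\qquad∎$$

### 3.4 Proximal steps

**Lemma 7.** Let $\psi$ be a known 1-strongly convex function whose subgradients on $\mathcal K$ have norm at most $n^3$. With $n^{1+o(1)}$ expected queries, we can find the minimizer of $P=F+\psi$ over $\mathcal K$ to within distance $n^{-5}$, with probability $1-O(n^{-4})$.

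*Proof.* Let $\theta^*$ be the minimizer and $P^*=P(\theta^*)$. Prepare an anchor $a$, and write $\delta=P(a)-P^*$.

Set $\eta=\kappa/(64k^2)$. Starting at $\theta_0=a$, perform $1/\eta$ steps
$$\theta_{t+1}=\Pi_{\mathcal K}\bigl(\theta_t-\eta(\hat g_t+\psi'_t)\bigr).$$
Here $\Pi_{\mathcal K}$ is Euclidean projection, $\hat g_t$ comes from Lemma 6, and $\psi'_t\in\partial\psi(\theta_t)$. These steps cost $O(k^3bN)=n^{1+o(1)}$ expected queries in total.

Compare the iterates with the midpoint $c=(a+\theta^*)/2$. Writing $z_t=g(\theta_t)+\psi'_t$, we have
$$\langle z_t,\theta_t-a\rangle\ge P(\theta_t)-P(a)+D(\theta_t),\qquad \langle z_t,\theta_t-\theta^*\rangle\ge P(\theta_t)-P^*.$$
Averaging the two inequalities gives
$$\langle z_t,\theta_t-c\rangle\ge P(\theta_t)-P^*-\tfrac12\delta+\tfrac12D(\theta_t). \tag{5}$$

On the other hand, expanding $\|\theta_{t+1}-c\|^2$ and applying Lemma 6 gives
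$$\mathbb E\langle z_t,\theta_t-c\rangle\le\frac{\mathbb E\|\theta_t-c\|^2-\mathbb E\|\theta_{t+1}-c\|^2}{2\eta}+\eta(8kn+n^6)+\tfrac12\mathbb E D(\theta_t).$$
The last term cancels against the one in (5).

Let $\bar\theta$ be the average of the iterates $\theta_t$ with $0\le t<1/\eta$. Strong convexity gives $\|a-c\|^2\le\delta/2$. Summing over $t$ and using convexity,
$$\mathbb E[P(\bar\theta)-P^*]\le\tfrac12\delta+\tfrac12\|a-c\|^2+\kappa n^6\le\tfrac34\delta+\kappa n^6.$$

Start with $a=0$, whose gap is polynomially bounded. Repeat $O(\log n)$ times, using $\bar\theta$ as the next anchor; Lemma 5 covers these adaptively chosen anchors. The expected gap becomes at most $5n^{-14}$. By Markov's inequality it is at most $n^{-10}/2$ with probability $1-O(n^{-4})$. Strong convexity then bounds the distance by $n^{-5}$. ∎

### 3.5 Proof of Proposition 4

Let $\theta^*$ now denote the minimizer of
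$$\Phi(\theta)=F(\theta)+Z\|\theta\|+\frac{\|\theta\|^2}{2n}.$$
Goodness and (2) give $\Phi(\theta)\ge\Phi(0)-20n+\|\theta\|^2/(2n)$. Hence $\|\theta^*\|<7n$, and $\theta^*\in\mathcal K$.

By optimality, $F$ has a subgradient at $\theta^*$ of norm at most $Z+7$. Using (2) again,
$$H(\theta)\ge H(\theta^*)-4n-(Z+7)\|\theta-\theta^*\|\qquad\text{for all }\theta.$$
It suffices to find $x$ with $\|x-\theta^*\|\le n^{-3}$. Then $\|x\|\le8n$, and the Lipschitz bound on $H$ shows that $p+Tx$ is $(8n,Z+7)$-good.

Consider the Moreau envelope
$$f(y)=\min_{\theta\in\mathcal K}\left\{\Phi(\theta)+\tfrac12\|\theta-y\|^2\right\}.$$
It is 1-smooth and $\beta^2$-strongly convex, where $\beta=(n+1)^{-1/2}$, and its minimizer is $\theta^*$. Its gradient is $y$ minus the minimizing $\theta$. For $\|y\|\le n^2$, Lemma 7 computes this gradient to error $n^{-5}$.

Starting from $x=v=0$, run Nesterov's iteration [Nes04, §2.2]:
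$$y=\frac{x+\beta v}{1+\beta},\qquad x^+=y-\nabla f(y),\qquad v^+=(1-\beta)v+\beta y-\frac{\nabla f(y)}\beta.$$
From any state, an exact step multiplies the potential
$$\mathcal E=f(x)-f(\theta^*)+\tfrac12\beta^2\|v-\theta^*\|^2$$
by at most $1-\beta$.

By smoothness, $\sqrt{f-f(\theta^*)}$ is $(1/\sqrt2)$-Lipschitz. A gradient error of norm $\rho$ therefore changes $\sqrt{\mathcal E}$ by at most $\rho$. Consequently,
$$\sqrt{\mathcal E_t}\le(1-\beta)^{t/2}\sqrt{\mathcal E_0}+tn^{-5},\qquad \mathcal E_0=O(n).$$

During the first $O(\sqrt n\log n)$ steps all iterates have norm $O(n)$, so Lemma 7 applies. After that many steps, $\|x-\theta^*\|\le n^{-3}$. The expected cost is $n^{3/2+o(1)}$, and a union bound gives the failure probability. ∎

## 4. Rounding to two nearly equal bases

**Proposition 8.** Suppose $p$ is $(\Delta,0)$-good, with $\Delta>0$. With $n^{3/2+o(1)}$ expected queries, we can find, with probability $1-o(1)$, weights $p'$ and $p'_i$-maximum bases $B_i$ of $M_i$ such that
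$$\|p'-p\|_\infty\le2\Delta,\qquad \|(p'_1+p'_2)-(p_1+p_2)\|_\infty\le\frac{\Delta}{12n},$$
and $|B_1\setminus B_2|=O(\sqrt n\log^2n)$.

The *level graph* $\Gamma(p)$ is a bipartite multigraph. Its left vertices are the distinct values of $p_1$, and its right vertices are those of $p_2$. Each $e\in V$ is an edge joining $p_1(e)$ to $p_2(e)$. We will make this graph a forest while keeping the weights good.

**Lemma 9 (merging close values).** If $p$ is $(s,Z)$-good with $s>0$, we can compute, without queries, a $(0,Z+1)$-good vector $\bar p$ with $\|\bar p-p\|_\infty\le2ns$.

*Proof.* Sort the values of each $p_i$, and cut the list wherever consecutive values differ by more than $2s$. Replace each value by the least value in its block.

Take any $\theta$ with $\|\theta\|=s$, and put $B=B(p+T\theta)$. The perturbation preserves the order between blocks, so $B$ is $\bar p$-maximum by (F1). Goodness gives
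$$(T\theta)(B)\ge H_p(\theta)-H_p(0)\ge-(Z+1)\|\theta\|.$$
For every $\lambda\ge0$, evaluating at this same base gives
$$H_{\bar p}(\lambda\theta)\ge H_{\bar p}(0)-(Z+1)\|\lambda\theta\|.$$
Every vector has the form $\lambda\theta$. ∎

**Lemma 10 (doubling the girth).** Suppose $p$ is $(0,Z)$-good, $Z\le n/2$, and $\Gamma(p)$ has no cycle of length at most an integer $\ell\ge1$. Let $\varepsilon>0$ be at most $n^{-3}$ times every gap between distinct values of either $p_i$.

With $n^{3/2+o(1)}$ expected queries and failure probability $O(n^{-2})$, we can find a $(0,Z+O(\log n))$-good $p'$ whose level graph has no cycle of length at most $2\ell$. Each coordinate of $p$ changes by at most $3n\varepsilon$, and each coordinate of $p_1+p_2$ by at most $2\varepsilon$.

*Proof.* Add a uniform random vector $\rho\in[0,\varepsilon]^V$ to $p_1$. The result is $(n\varepsilon,Z)$-good. Apply Proposition 4 $O(\log n)$ times, until the first parameter is $s\le\varepsilon n^{-9}$. These calls move each weight by at most $n\varepsilon$ in total and preserve the sum of the two weight vectors.

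Apply Lemma 9 to obtain $p'$. The movement bounds follow, and
$$\|(p'_1+p'_2)-(p_1+p_2)-\rho\|_\infty\le4ns. \tag{6}$$

Distinct values of each $p_i$ remain distinct. A cycle of length at most $2\ell$ in $\Gamma(p')$ is therefore a closed trail in $\Gamma(p)$. It must be a single cycle there, since otherwise it would contain a cycle of length at most $\ell$.

Around this cycle, the alternating sums of both $p_1+p_2$ and $p'_1+p'_2$ vanish. By (6), the alternating sum of $\rho$ has absolute value at most $4\varepsilon n^{-7}$. For a fixed cycle this has probability at most $8n^{-7}$.

Finally, $\Gamma(p)$ has only $O(n^4)$ cycles of length at most $2\ell$, by the argument of [FGT16]. Mark at most four oriented edges of such a cycle so that the intervening paths have length at most $\ell/2$. Each path is determined by its endpoints, since two different choices would give a cycle of length at most $\ell$. Thus the marked edges determine the cycle. A union bound finishes the proof. ∎

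**Lemma 11 (forests).** If $p$ is $(0,Z)$-good and $\Gamma(p)$ is a forest, then $O(n)$ queries suffice to find $p_i$-maximum bases with $|B_1\setminus B_2|\le Z\sqrt n$.

*Proof.* Put $M'_i=M_i^{p_i}$. By (F3), each vertex of the forest carries one summand of $M'_1$ or $M'_2$, defined on its incident edges.

Root each tree and scan the edges in order of decreasing depth. Add an edge to $I$ whenever independence in both $M'_1$ and $M'_2$ is preserved. By (F3), this costs $O(n)$ queries. Let $I_1$ consist of the accepted edges whose endpoint nearer the root is a left vertex, and let $I_2=I\setminus I_1$.

A rejected edge is spanned, in the summand at one of its endpoints, by previously accepted edges. All those edges lead from that endpoint to its children. Hence, with $A=\operatorname{span}_{M'_1}(I_1)$,
$$V\setminus A\subseteq\operatorname{span}_{M'_2}(I_2).$$

For sufficiently small $\lambda>0$, goodness and (F1) give
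$$-Z\sqrt n\le\frac{H_p(\lambda\mathbf 1_A)-H_p(0)}\lambda=\operatorname{rk}_{M'_1}(A)+\operatorname{rk}_{M'_2}(V\setminus A)-r_0\le|I|-r_0.$$
Extend $I$ greedily to a base of each $M'_i$. ∎

*Proof of Proposition 8.* Apply Proposition 4 until the first parameter is at most $\Delta/n^3$, and then apply Lemma 9. The result is $(0,O(\log n))$-good.

Next apply Lemma 10 for $\ell=1,2,4,\dots$, always with $\varepsilon\le\Delta/n^3$. After $\lceil\log n\rceil$ rounds, the level graph is a forest and the weights are $(0,O(\log^2n))$-good. Apply Lemma 11.

Each weight has moved by at most $\Delta+o(\Delta)$, and each coordinate of $p_1+p_2$ by $O(\Delta/n^2)$. ∎

## 5. Shortest paths from batched relaxations

Let $G$ be a digraph with at most $n$ vertices and positive integer arc lengths $\ell$. Put $\ell(u,v)=\infty$ for absent arcs.

A *relaxation* takes vertex sets $X,Y$ and labels $a$ on $X$. For each $v\in Y$, it returns an arc $(u,v)$ with $u\in X$ minimizing $a(u)+\ell(u,v)$, together with its length, if such an arc exists. Its *cost* is $|X|+|Y|$. We also allow relaxations in the reversed graph.

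**Proposition 12.** Given a set of sources, relaxations of total cost $n^{1+o(1)}$ suffice to find all distances smaller than $n^5$, and corresponding shortest paths, with probability at least $1-n^{-5}$.

Lemma 3 implements relaxations in the usual unit-length exchange graph, and the sources and sinks of that graph take $O(n)$ queries to find. So Proposition 12 implies Theorem 2.

In this section, set
$$L=\lceil10\log n\rceil,\quad J=L^2,\quad \varepsilon=\frac1{3L^2},\quad t=\left\lceil\sqrt{\frac{\log n}{\log\log n}}\right\rceil,\quad K=\lfloor n^{1/t}\rfloor+1.$$
Then $K^t>n$ and $KL^{O(t)}=n^{o(1)}$.

### 5.1 Schedules

We keep a set $R$ of recorded arcs. Distances in $R$ can be computed at no cost. Put
$$c(u,v)=\min\{\ell(u,v),\operatorname{dist}_R(u,v)\}.$$

A *schedule* $\sigma$ is a sequence of vertices, with repetitions allowed. A *route* is a nonempty subsequence $v_0,\dots,v_m$, and its length is $\sum_jc(v_{j-1},v_j)$. Every finite-length route represents a walk of the same length in $G$. Let $d_\sigma(u,v)$ be the least length of a route from $u$ to $v$.

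A **sweep** takes initial labels $a$ and computes $\min_u(a(u)+d_\sigma(u,v))$ for all $v$. It is a dynamic program over positions in $\sigma$:

1. Recursively process the first half.
2. Update the second half from the first, using one relaxation and the recorded distances. A repeated vertex uses its least label.
3. Recursively process the second half.

The cost is $O(|\sigma|\log|\sigma|)$. After a sweep from one source, the returned arcs together with $R$ contain walks attaining all computed values. Backward sweeps are symmetric.

Say that $\sigma$ *serves* a path $P$ with stretch $\gamma\ge1$ if some subsequence of $P$, containing both endpoints, is a route of length at most $\gamma\ell(P)$. Two properties follow directly.

- **Restriction.** If $P$ lies in $S$, then the schedule $\sigma|_S$, obtained by deleting vertices outside $S$, still serves it.
- **Concatenation.** If $P$ consists of $P_1$, one arc, and $P_2$, and $\sigma_i$ serves $P_i$ with stretch $\gamma$, then $\sigma_1\sigma_2$ serves $P$ with stretch $\gamma$.

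Also, for an integer $m\ge1$, a path of length less than $m\delta$ splits greedily into at most $m$ pieces of length less than $\delta$, joined by single arcs. Thus writing a schedule twice doubles the range of lengths it serves. The next lemma restores its size.

**Lemma 13 (compression).** There is $Q=L^{O(t)}$ with the following property. Suppose $|\sigma|\le2Q|V(G)|$ and $\sigma$ serves all paths of length less than $\Lambda\le2n^5$ with stretch $\gamma\le2$.

At cost $|V(G)|KL^{O(t)}$ and with failure probability at most $n^{-10}$, we can enlarge $R$ and construct a schedule of size at most $Q|V(G)|$ that serves those paths with stretch $\gamma+\varepsilon$.

*Proof.* Call paths of length less than $\Lambda$ *short*. All sweeps in the construction use the old $R$. Their returned arcs are added to $R$ at the end.

Let $d_S^j$ be route distance in $j$ consecutive copies of $\sigma|_S$. It does not increase when $S$ or $j$ grows, and
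$$d_S^{i+j}(u,w)\le d_S^i(u,v)+d_S^j(v,w).$$
Give each vertex the weight
$$\nu(v)=1+\frac{\text{number of occurrences of }v\text{ in }\sigma}{Q}.$$
Then $\nu(V(G))\le3|V(G)|$, and $\sigma|_S$ has size at most $Q\nu(S)$.

We define two mutually recursive procedures, Build and Split.

**Build$(U)$** returns a schedule serving all short paths in $G[U]$ with stretch $\gamma+\varepsilon$. For empty $U$, it returns the empty sequence.

Otherwise, sample $O(KL)$ uniform *hubs* from $U$. Use sweeps to compute $d_U^J$ and $d_U^{J+1}$ to and from every hub.

For each scale $s=1,2,4,\dots<\Lambda$, put $\delta=\varepsilon s/(2J)$. Call $u,v$ *close* at this scale if both $d_U^J(u,v)$ and $d_U^J(v,u)$ are at most $J\delta$. Let $U_s$ consist of the vertices of $U$ close to no hub. By sampling, with high probability,
$$\text{each vertex of }U_s\text{ is close to fewer than }|U|/(10K)\text{ vertices}. \tag{7}$$

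Compute $\sigma_s=\mathrm{Split}(U_s)$. This schedule will serve all paths in $G[U_s]$ of length less than $\delta/2$, with stretch $\gamma+\varepsilon$. Return two listings of $U$, followed by $m=8J/\varepsilon$ copies of each $\sigma_s$.

To check correctness, take a short path $P$ in $G[U]$ from $u$ to $v$, with length in $[s,2s)$. If it contains a vertex close to a hub $x$, then
$$d_U^{J+1}(u,x)+d_U^{J+1}(x,v)\le\gamma\ell(P)+2J\delta\le(\gamma+\varepsilon)\ell(P).$$
The corresponding walk is recorded, so the two listings of $U$ serve $P$. Otherwise $P$ lies in $U_s$. It splits into at most $m$ pieces of length less than $\delta/2$, so the copies of $\sigma_s$ serve it. The listings also serve single-vertex paths.

**Split$(S)$** inherits $U$ and $\delta$ from its Build call. If $|S|\le|U|/K$, it returns $\mathrm{Build}(S)$. Otherwise, define nested balls by $\mathcal B_0(A)=A$ and
$$\mathcal B_j(A)=\{v\in S:\min_{u\in A}d_S^j(u,v)\le j\delta\}.$$
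One sweep computes any such ball.

By (7), each vertex of $S$ is close to fewer than $|S|/10$ vertices. Two vertices that lie in each other's $J$-ball are close. Counting ordered pairs gives
$$\sum_{u\in S}|\mathcal B_J(\{u\})|\le0.55|S|^2.$$
So at least a fifth of the vertices have $J$-balls of size at most $0.7|S|$.

Backward sweeps from $O(L)$ uniform samples estimate all these ball sizes within $0.05|S|$, with high probability. Let $A_0$ consist of the vertices with estimate at most $0.75|S|$. Then $|A_0|\ge|S|/5$, and each member has a $J$-ball of size at most $4|S|/5$.

For $i=0,1,\dots$, maintain $|\mathcal B_{iL}(A_i)|\ge|S|/5$ as follows. Stop if $|\mathcal B_{(i+1)L}(A_i)|\le4|S|/5$. Otherwise divide $A_i$ into two halves, and let $A_{i+1}$ be the half with the larger $(i+1)L$-ball. That ball has size at least $2|S|/5$. A singleton satisfies the stopping test whenever $(i+1)L\le J$, so the process stops with $i\le\lceil\log n\rceil<L$.

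Choose $j\in[iL,(i+1)L)$ minimizing the $\nu$-weight of $\mathcal B_{j+1}(A_i)\setminus\mathcal B_j(A_i)$. For $X=\mathcal B_j(A_i)$ and $Y=\mathcal B_{j+1}(A_i)$, we obtain
$$|S\setminus X|,\ |Y|\le\tfrac45|S|,\qquad \nu(S\setminus X)+\nu(Y)\le(1+1/L)\nu(S). \tag{8}$$
Return $\mathrm{Split}(S\setminus X)$ followed by $\mathrm{Split}(Y)$.

Since $\gamma\le2$, a path in $G[S]$ of length less than $\delta/2$ stays in $Y$ once it visits $X$. It therefore has a prefix in $S\setminus X$ and a remaining suffix in $Y$, either possibly empty. Concatenation proves correctness. The stretch does not grow through the recursion.

**Size and cost.** Each Split recursion has depth at most $L$ before reaching Build calls. By (8), the total weight at any level, and also over its leaves, is at most $(1+1/L)^L\nu(U)\le3\nu(U)$.

There are at most $L$ scales, and each nested Build call shrinks its set by a factor of at least $K$. Put $C=2+3Lm=L^{O(1)}$. Induction gives
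$$|U|<K^i\quad\Longrightarrow\quad|\mathrm{Build}(U)|\le C^i\nu(U).$$
Thus $\mathrm{Build}(V(G))$ has the required size with $Q=3C^t$.

The total weight of all calls is $L^{O(t)}|V(G)|$. A call on a set $S$ makes $O(KL)$ sweeps, each on a sequence of size at most $(J+1)Q\nu(S)$. This proves the cost bound.

There are polynomially many sampling events. Sufficiently large constants in the sample sizes, Chernoff bounds, and a union bound give the stated failure probability. We abort if a required split is not found. ∎

Start with $R=\emptyset$ and any listing of the vertices, which serves all paths of length less than 1. Double and compress at most $L$ times. At cost $|V(G)|n^{o(1)}$, we obtain a schedule serving all paths of length less than $n^5$ with stretch $1+1/(3L)$.

### 5.2 Exact distances

*Proof of Proposition 12.* We solve a more general task. We are given a set $U$, an interval $[\alpha,\beta)$, and labels $a\ge\alpha$ that are integers or $\infty$. The task is to determine all values
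$$d(v)=\min_{u\in U}\bigl(a(u)+\operatorname{dist}_{G[U]}(u,v)\bigr)$$
that are smaller than $\beta$. Initially the interval is $[0,n^5)$, sources have label zero, and all other labels are infinite.

If $\beta-\alpha\le1$, the answers are exactly the labels below $\beta$, because arcs have length at least 1.

Otherwise construct a fresh schedule for $G[U]$ and sweep it. With $\lambda=(\beta-\alpha)/(3L)$, the resulting estimates satisfy $\tilde d\ge d$, and
$$\tilde d(v)\le d(v)+\lambda\qquad\text{whenever }d(v)<\beta.$$
Divide the middle third of $[\alpha,\beta)$ into $L$ intervals of length $\lambda$. Choose one, $[\mu,\mu+\lambda)$, containing at most $|U|/L$ estimates.

First recurse on $U_1=\{v:\tilde d(v)<\mu+\lambda\}$ with interval $[\alpha,\mu)$. This set contains $U_0=\{v:d(v)<\mu\}$ and all shortest paths to it. The call therefore identifies $U_0$ and its distances.

Next, update the labels of $U_2=U\setminus U_0$ by one relaxation from $U_0$, using the exact distances. The new labels are at least $\mu$ and induce the correct distances in $G[U_2]$. Recurse on $U_2$ with interval $[\mu,\beta)$.

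Every vertex of $U_1\cap U_2$ has its estimate in $[\mu,\mu+\lambda)$. Hence $|U_1|+|U_2|\le(1+1/L)|U|$. Intervals shrink to at most two thirds of their length, so the recursion has depth at most $L$. Each level has total size at most $3n$.

The total cost is therefore $n^{1+o(1)}$, and a union bound gives the success probability. Storing the arc behind each label update recovers shortest paths. ∎

## 6. Proof of Theorem 1

The remaining step is the classical augmentation with two bases; compare [Fra81, FZ95, SI95].

**Lemma 14.** Let $q=(q_1,q_2)$ be integral, and suppose $h(q)\le(q_1+q_2)(B^\circ)+n^3$ for some common base $B^\circ$. Let $B_1\ne B_2$ be $q_i$-maximum bases of $M_i$.

With $n^{1+o(1)}$ queries and failure probability at most $n^{-5}$, we can decrease $|B_1\setminus B_2|$ by one. The weights remain integral, the bases remain maximum, $q_1+q_2$ is unchanged, and $h(q)$ does not increase.

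*Proof.* Form a digraph on $V$ with two types of arcs:

- For each exchange pair $(u,v)$ of $B_1$ in $M_1$, add $u\to v$ with length $q_1(u)-q_1(v)$.
- For each exchange pair $(u,v)$ of $B_2$ in $M_2$, add $v\to u$ with length $q_2(u)-q_2(v)$.

Lengths are nonnegative by (F1). Let $X=B_1\setminus B_2$ and $Y=B_2\setminus B_1$, and let $d$ denote distance from $X$. Put
$$\lambda=\min\{n^3+1,\ \min_{y\in Y}d(y)\},\qquad \pi=\min(d,\lambda).$$

Replace $q$ by $q+T\pi$. The triangle inequality keeps all lengths nonnegative, so both bases remain maximum. The value $h(q)$ decreases by $\lambda|Y|$. By (1), $\lambda\le n^3$, so $\lambda$ is the distance from $X$ to $Y$.

To compute $\pi$, apply Proposition 12 with each original length $\ell$ replaced by $n\ell+1$. This also finds a shortest $X$–$Y$ path with the fewest arcs. For each arc type, the length is a function of the tail plus a function of the head. Lemma 3 therefore implements relaxations with $O(\log n)$ queries per unit of cost.

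Under the new weights, this path has zero-length arcs and no zero-length forward shortcut. Its type-$i$ arcs thus form the unique perfect matching between the elements they remove and insert, among exchange pairs of $B_i$ in $M_i^{q_i}$. By (F2), performing these exchanges gives new maximum bases.

The interior of the path avoids $X\cup Y$, and each interior vertex enters both bases or leaves both. Each endpoint changes status in exactly one base. So $|B_1\triangle B_2|$ decreases by two. ∎

*Proof of Theorem 1.* Maintain a common base $B$, weights $p$, and a bound $\Delta$ satisfying
$$p_1+p_2=w,\qquad h(p)\le w(B)+\Delta. \tag{9}$$
Initially $B$ is the base of added elements, $p=(w,0)$, and $\Delta=nW$. We show how to halve $\Delta$.

By (1), $p$ is $(\Delta,0)$-good. Apply Proposition 8 to get $p',B_1,B_2$. Put
$$\gamma=\frac{\Delta}{12n},\qquad q=\lfloor p'/\gamma\rfloor.$$
By (F1), each $B_i$ is $q_i$-maximum. Moreover,
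$$\|\gamma(q_1+q_2)-w\|_\infty\le3\gamma,\qquad \|\gamma q-p\|_\infty\le2\Delta+\gamma.$$
Together with (9), these bounds give $h(q)-(q_1+q_2)(B)=O(n^2)$, so Lemma 14 applies.

After $O(\sqrt n\log^2n)$ applications, we have a common base $B^+$ that is maximum for both current vectors $q_i$. Set $p_1^+=\gamma q_1$ and $p_2^+=w-p_1^+$. Since $\|p_2^+-\gamma q_2\|_\infty\le3\gamma$,
$$h(p^+)-w(B^+)\le6n\gamma=\Delta/2.$$

This attempt uses $n^{3/2+o(1)}$ expected queries and succeeds with probability $1-o(1)$. Cut it off at a sufficiently large constant multiple of that budget. By Markov's inequality, it still succeeds with probability at least $1/2$.

We can check that $B^+$ is a common base, and verify (9) for $\Delta/2$, with $O(n)$ queries. Repeat the attempt until the check passes.

After $O(\log(nW))$ successful halvings, $\Delta<1$. By (1), (9), and integrality of $w$, the current common base is optimal. Deleting the added elements gives the answer. The expected number of queries is $n^{3/2+o(1)}\log(2W)$. ∎

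## 7. Open questions

We do not know whether $n^{1+o(1)}\sqrt r$ independence queries suffice for all $r$, or whether Theorem 1 can be derandomized. We prove no matching lower bound, and an exponent below $3/2$ remains open even with rank queries.
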